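\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[linktocpage=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\numberwithin{equation}{section}

\newcommand{\g}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fz}{\mathfrak z}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fc}{\mathfrak c}
\newcommand{\sll}{\mathfrak{sl}}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
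\newcommand{\U}{\mathbf U}
\newcommand{\Ut}{\mathbf U^\theta}
\newcommand{\Ht}{\mathcal H^\theta}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\bT}{\mathbf T}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\KZ}{\mathrm{KZ}}

\begin{document}
\title{Derived Hall algebras and quantum Vinberg pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The $\imath$Hall algebras quantize the fixed points of an involution by dividing a derived category by its shift functor. We pass from involutions to automorphisms of higher order. To a stable grading $\theta$ of order $m$ on a simple Lie algebra $\g$ we attach an $m$-th root of the double shift, acting on the derived Hall algebra. The corresponding twisted cocenter is shown to be an algebra which deforms $U(\g^\theta)$. It admits a universal $K$-matrix and an action of the braid group of a complex reflection group, and its modules form a braided module category over $U_q(\g)$-modules. We then prove a Kohno--Drinfeld theorem, identifying this category with the one defined by the cyclotomic KZ equations of $(\g,\theta)$.
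\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{}

Hall algebras turn periodic derived categories into quantum groups. Period $2$ gives the Drinfeld--Jimbo algebras \cite{Br13}. Period $1$ gives the split $\imath$quantum groups \cite{LW22}, which are Letzter's $q$-analogues \cite{Let99} of the fixed points of a Chevalley involution. Lu, Ruan and Wang \cite{LRW23} carried the $1$-periodic construction over to the projective line. They showed that the two presentations of the $q$-Onsager algebra come from two hearts in one derived category. This suggests that the real input is a derived category together with one symmetry, the shift $\Sigma$, and that other symmetries should lead to other quantum algebras.

In Lie theory, the step beyond involutions is Vinberg's theory \cite{Vi76} of an automorphism $\theta$ of finite order $m$ of a simple Lie algebra $\g$. The restricted Weyl group is replaced there by a complex reflection group $W_\theta$. The role of the Chevalley involution is played by the \emph{stable} automorphisms \cite{RLYG12}, and it is the only stable automorphism of order $2$. Here are some others.
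\[
\begin{array}{c|ccccccc}
\g&\mathfrak{sp}_{2dr}&D_4&F_4&E_6&E_8&E_8&E_8\\ \hline
m&2d&3&3&3&3&4&5\\
\g^\theta&\mathfrak{gl}_r^{\oplus d}&\sll_3&\sll_3^{\oplus2}&\sll_3^{\oplus3}&\sll_9&\mathfrak{so}_{10}\oplus\sll_4&\sll_5^{\oplus2}\\
W_\theta&G(2d,1,r)&G_4&G_5&G_{25}&G_{32}&G_{31}&G_{16}
\end{array}
\]

For $m=2$ the quantum theory is highly developed. It includes universal $K$-matrices \cite{BW18,BK19}, braided module categories \cite{Ko20} and relative braid group symmetries \cite{KP11,WZ23}. For general $m$, Enriquez \cite{En07} constructed a braided module category analytically, from the cyclotomic Knizhnik--Zamolodchikov (KZ) equations. An algebraic model for it was found by Brochier \cite{Bro12} when $\g^\theta$ is a Cartan subalgebra, and by De Commer, Neshveyev, Tuset and Yamashita \cite{DNTY23} when $m=2$. Outside these two cases we know of no algebra that has been shown to play the part of the $\imath$quantum group.

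\subsection{}

We construct such an algebra for every stable automorphism, inner or outer, of every simple Lie algebra.

We start from the bosonic extension $A$ of $U_q^+(\g)$. In simply laced types it is the generic form of the twisted derived Hall algebra of a Dynkin quiver \cite{To06,HL15}. The braid group acts on $A$ \cite{KKOP24b}, and $\theta$ determines a braid symmetry $\tau$ with $\tau^m=\Sigma^2$. Our main object is the twisted cocenter
\[
\Ht=A\big/\operatorname{span}\{xy-\tau(y)x\mid x,y\in A\}.
\]
The span is not an ideal. Nevertheless $\Ht$ is an algebra: two classes are multiplied after moving their representatives far apart by powers of $\tau$.

We work over the local ring $R$ of $\C[q^{1/D}]$ at $q^{1/D}=1$, for a suitable integer $D$, and put $h=q-1$. Dividing the generators of $\Ht$ by $h$ gives a second $R$-form $\Ut$ of the same algebra.

\begin{mainthm}[Theorems \ref{thm:PBW} and \ref{thm:limit}, Proposition \ref{prop:braid}]\label{A}
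Let $\theta$ be stable. Then $\Ht$ is a noetherian domain, and both $\Ht$ and $\Ut$ have PBW bases on $\dim\g^\theta$ generators. The $h$-adic completion of $\Ut$ is isomorphic to $U(\g^\theta)[[h]]$. The braid group of $W_\theta$ acts on $\Ut$ by algebra automorphisms.
\end{mainthm}

For $m=2$ we have $\tau=\Sigma$, and we recover the split $\imath$quantum group; see Example \ref{ex:split}.

\subsection{}

An $\imath$quantum group is tied to $U_q(\g)$ by its coideal property. For general $m$ the tie is a monoidal functor into bimodules. Let $\sigma$ be the diagram automorphism in the outer class of $\theta$, and let $\cC$ be the braided category of finite rank weight modules over $U_q(\g)\rtimes\langle\sigma\rangle$, with braiding $c$.

\begin{mainthm}[Theorems \ref{thm:monoidal} and \ref{thm:K}]\label{B}
There is a monoidal functor $V\mapsto M_V$ from $\cC$ to $\Ht$-bimodules, with $M_V\cong V\otimes\Ht$ as a right module. It has a natural automorphism $\cK$ such that, on $M_V\otimes_{\Ht}M_{V'}=M_{V\otimes V'}$,
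\[
\cK_{V\otimes V'}=\cK_V\otimes\cK_{V'},\qquad
\cK_V\otimes1=c_{V',V}\,(1\otimes\cK_V)\,c_{V,V'}.
\]
\end{mainthm}

The same holds over $\Ut$. Thus $\Ut$-modules form a braided module category over $\cC$, and $\cK$ is a universal $K$-matrix for the pair $(\g,\g^\theta)$. Theorem \ref{B} is proved first, because the classical limit in Theorem \ref{A} is deduced from it.

\subsection{}

All the structure constants in Theorem \ref{B} are rational functions of $q^{1/D}$. Enriquez's associator, in contrast, is a series whose coefficients are multiple polylogarithms at roots of unity. Our last main result says that the two constructions agree.

\begin{mainthm}[Theorem \ref{thm:KD}]\label{C}
After $h$-adic completion, the braided module category of $\Ut$-modules is equivalent to the cyclotomic KZ category of $(\g,\theta)$. In particular, the monodromy of the cyclotomic KZ equations is given by the $R$-matrix of $U_q(\g)$ and the $K$-matrix $\cK$.
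\end{mainthm}

\subsection{}

Several ideas below are borrowed. Transporting localized bimodules along a lattice, in order to multiply and braid them, comes from Doplicher--Haag--Roberts theory; see \cite{Jo23}. That a $K$-matrix is a rotation around an annulus is the viewpoint of \cite{BBJ18}. The passage from $\Ht$ to $\Ut$ is Drinfeld's quantum duality principle. The proof of Theorem \ref{C} follows the cohomological method of \cite{Dr90,Bro12,DNTY23}.

Some questions remain. We do not treat automorphisms that are not stable, which correspond for $m=2$ to the non-split symmetric pairs. Formula \eqref{eq:L} suggests that $\Ht$ is isomorphic to one of Sevostyanov's $q$-W algebras \cite{Sev11}, and we do not prove this. We also expect the braid group action to be the monodromy of a Casimir type connection on the Cartan subspace.

\subsection{}

Section \ref{sec:prelim} recalls the algebra $A$ and attaches $\tau$ to $\theta$. Section \ref{sec:bimod} turns $U_q(\g)$-modules into $A$-bimodules. Their twisted cocenters are studied in Section \ref{sec:cocenter}, where Theorem \ref{B} is proved. The proof of Theorem \ref{A} is completed in Section \ref{sec:limit}, and Theorem \ref{C} is proved in Section \ref{sec:KZ}.

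\section{Derived Hall algebras and stable gradings}\label{sec:prelim}

This section fixes conventions, collects the known facts about $A$ that we use, and cuts $A$ into blocks permuted by $\tau$.

\subsection{The quantum group}

Let $\g$ be a complex simple Lie algebra with Cartan subalgebra $\ft$, simple roots $\alpha_i$ $(i\in I)$, Cartan matrix $(c_{ij})$, Weyl group $W$ and braid group $\Br$. Let $N$ be the number of positive roots. Short roots have $(\alpha,\alpha)=2$, and $q_i=q^{(\alpha_i,\alpha_i)/2}$. The integer $D$ is chosen so that all fractional powers of $q$ below lie in $R$. The element $h=q-1$ is a uniformizer of $R$, and $\F$ denotes the field of fractions.

Let $\U$ be the quantum group over $\F$, with the conventions of \cite{Lus93}. In particular
\[
\Delta(E_i)=E_i\otimes1+K_i\otimes E_i,\qquad \Delta(F_i)=F_i\otimes K_i^{-1}+1\otimes F_i.
\]
Put $\kappa_i=q_i^{-1/2}(1-q_i^2)$, $e_i=\kappa_iE_i$ and $f_i=-\kappa_iK_iF_i$. Both the $e_i$ and the $f_i$ satisfy the quantum Serre relations. We have $\Delta(x)=x\otimes1+K_i\otimes x$ for $x=e_i,f_i$, and
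\begin{equation}\label{eq:ef}
f_ie_j-q^{(\alpha_i,\alpha_j)}e_jf_i=\delta_{ij}(1-q_i^2)(1-K_i^2).
\end{equation}

Let $S_i$ be Lusztig's symmetry $T''_{i,-1}$, acting on $\U$ and on its finite dimensional modules. For $i\ne j$ set
\[
Y_{ij}(a,b)=\kappa_i^{c_{ij}}\sum_{r+s=-c_{ij}}(-q_i)^s\frac{a^r\,b\,a^s}{[r]_i!\,[s]_i!}.
\]
The formulas of \cite[37.1.3]{Lus93} then read
\begin{equation}\label{eq:S}
S_i(e_j)=Y_{ij}(e_i,e_j),\quad S_i(f_j)=Y_{ij}(f_i,f_j),\quad S_i(f_i)=e_i,\quad S_i(e_i)=-\kappa_iF_iK_i^{-1}.
\end{equation}
By \cite[5.2.3, 5.3.4]{Lus93}, on a tensor product of two modules we have
\begin{equation}\label{eq:Theta}
S_i=\Theta_i\,(S_i\otimes S_i),\qquad \Theta_i=\sum_{n\ge0}q_i^{-n^2/2}F_i^{(n)}\otimes e_i^n.
\end{equation}

Given a diagram automorphism $\sigma$, let $\cC$ be the category of weight graded $R$-lattices, stable under $E_i$, $F_i$ and $\sigma$, in finite dimensional type $1$ modules over $\U\rtimes\langle\sigma\rangle$. Of the two standard braidings we use the one for which
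\begin{equation}\label{eq:c}
c(v\otimes v')=q^{(\wt v,\wt v')}\,v'\otimes v\quad\text{if $v'$ is a highest weight vector}.
\end{equation}
Modulo $h$, the objects of $\cC$ are the representations of $\widetilde G=G\rtimes\langle\sigma\rangle$, where $G$ is the simply connected group of $\g$. Whenever $\wt$ is applied to an element, that element is assumed homogeneous.

\subsection{The bosonic extension}

Let $A_\F$ be the $\F$-algebra with generators $x_{i,p}$ $(i\in I,\ p\in\Z)$, of weight $(-1)^p\alpha_i$ and of \emph{level} $p$. The relations are the quantum Serre relations in each level and, for $p<r$,
\begin{equation}\label{eq:boson}
x_{i,p}x_{j,r}=q^{-(\wt x_{i,p},\wt x_{j,r})}x_{j,r}x_{i,p}+\delta_{ij}\delta_{r,p+1}(1-q_i^2).
\end{equation}
The shift is the automorphism $\Sigma(x_{i,p})=x_{i,p+1}$. We use two results from \cite{KKOP24a,KKOP24b}.
\begin{itemize}
\item[$\triangleright$] Each level generates a copy of $\U^+$, by $x_{i,p}\mapsto e_i$. As a vector space, $A_\F$ is the restricted tensor product of these copies, multiplied in decreasing order.
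\item[$\triangleright$] The formulas $T_i(x_{i,p})=x_{i,p+1}$ and $T_i(x_{j,p})=Y_{ij}(x_{i,p},x_{j,p})$ for $j\ne i$ define an action of $\Br$ on $A_\F$. The automorphism $T_i$ acts on weights by $s_i$.
\end{itemize}

Call a word $(i_k)_{k\in\Z}$ \emph{locally reduced} if any $N$ consecutive letters form a reduced word for $w_0$. For such a word define $\bT_k$ $(k\in\Z)$ by $\bT_0=1$ and $\bT_k=\bT_{k-1}T_{i_k}$, and put
\[
P_k=\bT_{k-1}(x_{i_k,0}),\qquad \beta_k=\wt P_k.
\]
An \emph{ordered monomial} is a product of the $P_k$ with weakly decreasing indices.

\begin{lemma}\label{lem:PBW}
The ordered monomials form a basis of an $R$-form $A$ of $A_\F$. It does not depend on the word, it is stable under $\Br$, $\Sigma$ and $\sigma$, and $A/hA$ is commutative. For $k<j$, the element
\begin{equation}\label{eq:LS}
P_kP_j-q^{-(\beta_k,\beta_j)}P_jP_k
\end{equation}
is an $R$-linear combination of ordered monomials in $P_{k+1},\dots,P_{j-1}$. It equals $1-q_{i_k}^2$ if $j=k+N$, and it vanishes if $j>k+N$.
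\end{lemma}

\begin{proof}
The elements $P_1,\dots,P_N$ are Lusztig's root vectors in level $0$, multiplied by $\kappa_{i_k}$. Their ordered monomials span an $R$-form of $\U^+$ which is independent of the reduced word and commutative modulo $h$, and they satisfy the Levendorskii--Soibelman relations \cite[\S9, \S12]{DP93}. Write $w_0\alpha_i=-\alpha_{i^*}$. Since $T_{w_0}(x_{i^*,p})=x_{i,p+1}$ and $i_{k+N}=i_k^*$, we have $P_{k+N}=\Sigma P_k$.

The automorphism $\bT_{k-1}^{-1}$ sends our root vectors to those of a shifted word, so in \eqref{eq:LS} we may take $k=1$. The case $j\le N$ was just recalled. The cases $j=N+1$ and $j>2N$ follow from \eqref{eq:boson}. If $N+1<j\le2N$, then $T_{i_1}^{-1}$ sends $P_1$ to level $-1$ and $P_j$ to level $1$, and \eqref{eq:boson} applies again. Stability under $T_i^{\pm1}$ follows by choosing a word with $i_1=i$.
\end{proof}

Hence any set of consecutive $P_k$ generates an iterated Ore extension of $R$.

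\subsection{Stable gradings}\label{subsec:stable}

Let $\theta$ be an automorphism of $\g$ of order $m\geq2$, and let $\zeta=e^{2\pi\sqrt{-1}/m}$. It is \emph{stable} if its $\zeta$-eigenspace contains a vector with closed orbit and finite stabilizer under the connected group of $\fk:=\g^\theta$. By \cite{RLYG12}, the stable automorphisms of order $m$ are, up to conjugacy, the lifts of those automorphisms $w$ of the root system which have order $m$, fix no nonzero vector of $\ft$, and have a regular eigenvector $z\in\ft$ with eigenvalue $\zeta$. All lifts of such a $w$ are conjugate.

Fix $w$ and $z$. After rescaling $z$ its real part is regular, and we take the chamber $C$ containing it as the dominant one. Write $w=u\sigma$, with $u\in W$ and $\sigma$ a diagram automorphism. Put
\[
\tau=T_u\,\sigma,\qquad l=2N/m.
\]

\begin{lemma}\label{lem:word}
There is a locally reduced word with $\bT_{nl}=\tau^n\sigma^{-n}$ for all $n\in\Z$. Let $A_n$ be the $R$-algebra generated by $P_{nl+1},\dots,P_{nl+l}$. Then $A_n=\tau^n(A_0)$ and $\tau^m=\Sigma^2$. The elements $w^n\beta_k$, for $0\le n<m$ and $1\le k\le l$, run through every root once.
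\end{lemma}

\begin{proof}
The path $t\mapsto\operatorname{Re}(e^{\sqrt{-1}\,t}z)$ crosses each root hyperplane exactly once in each half turn. So the chambers it visits for $0\le t\le\pi$ lie on a minimal gallery $C=C_0,\dots,C_N=-C$. Extend the gallery by $C_{k+N}=-C_k$. Its type is a locally reduced word.

At time $2\pi n/m$ the path lies in $w^nC$. The number of walls between $w^nC$ and $w^{n+1}C$ does not depend on $n$, so it equals $l$, and $C_{nl}=w^nC$. Thus $(i_{nl+1},\dots,i_{nl+l})$ is a reduced word for $\sigma^nu\sigma^{-n}$. This gives the formula for $\bT_{nl}$ and the assertion on roots. It also gives $A_n=\tau^n(A_0)$, because the algebra generated by the root vectors of a reduced word depends only on the Weyl group element. Finally $w^m=1$ implies $\sigma^m=1$, so $\tau^m=\bT_{2N}=\Sigma^2$.
\end{proof}

We fix this word. For an interval $J\subset\Z$, finite or not, let $A_J$ be the algebra generated by the $A_n$ with $n\in J$. Note that $A_{\ge0}$, $A_{\ge m}$ and $A_{<0}$ are the parts of $A$ in levels $\ge0$, $\ge2$ and $<0$.

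Let $\dot w\in\widetilde G$ be the reduction of $S_{i_1}\cdots S_{i_l}\sigma$ modulo $h$. It lifts $w$, so from now on we take $\theta=\Ad\dot w$.

\section{Bimodules over the derived Hall algebra}\label{sec:bimod}

Here we attach an $A$-bimodule to each $V\in\cC$. It is defined at the cut between levels $-1$ and $0$, and we show that it can be moved to every other cut.

\subsection{A coaction}

\begin{lemma}\label{lem:coaction}
There is a coassociative algebra homomorphism $\varrho:A_\F\to\U\otimes A_\F$ with
\[
\varrho(x_{i,p})=
\begin{cases}
K_{\wt x_{i,p}}\otimes x_{i,p}+\delta_{p,0}\,e_i\otimes1,&p\ge0,\\
K_{-\wt x_{i,p}}\otimes x_{i,p}+\delta_{p,-1}\,f_i\otimes1,&p<0.
\end{cases}
\]
\end{lemma}

\begin{proof}
In levels $0$ and $-1$ this is the coproduct of the $e_i$ and of the $f_i$. Coassociativity and the Serre relations follow. Now consider \eqref{eq:boson}. An element $y\in\U$ of weight $\nu$ satisfies $yK_\mu=q^{-(\nu,\mu)}K_\mu y$ and $K_{-\mu}y=q^{-(\mu,\nu)}yK_{-\mu}$. So the terms containing exactly one of $e_j\otimes1$ and $f_i\otimes1$ cancel. If $(p,r)\neq(-1,0)$, what remains is the required constant. If $(p,r)=(-1,0)$, what remains is $\delta_{ij}(1-q_i^2)K_i^2$ plus the left side of \eqref{eq:ef}, and their sum is $\delta_{ij}(1-q_i^2)$.
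\end{proof}

For $V\in\cC$ we regard $\Theta_i$ as an invertible element of $\End V\otimes A$, by replacing $e_i$ with $x_{i,0}$.

\begin{proposition}\label{prop:inter}
For $x\in A_\F$ we have $\varrho(T_ix)\,\Theta_i=\Theta_i\,(S_i\otimes T_i)\varrho(x)$ in $\End V\otimes A_\F$.
\end{proposition}

\begin{proof}
It suffices to treat the generators $x=x_{j,p}$. There are three cases.

(a) \emph{Either $p=-1$, or $p=0$ and $j\ne i$.} Let $\U'\subset\U$ be generated by all $e_k$, $f_k$ and $K_k^2$. By the triangular decomposition and \eqref{eq:ef}, there is a homomorphism $\U'\to A_\F$ with $e_k\mapsto x_{k,0}$, $f_k\mapsto x_{k,-1}$ and $K_k^2\mapsto0$. By \eqref{eq:Theta} we have $\Delta(S_iy)\Theta_i=\Theta_i(S_i\otimes S_i)\Delta(y)$ for all $y\in\U$. Take $y=f_j$, or $y=e_j$ with $j\neq i$. By \eqref{eq:S} this is an identity in $\End V\otimes\U'$, and its image is the required one.

(b) \emph{$x=x_{i,0}$ or $x=x_{i,-2}$.} We drop the index $i$. Relation \eqref{eq:boson} gives
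\[
x_0^nx_1=q^{2n}x_1x_0^n+(1-q^{2n})x_0^{n-1},\qquad
x_{-1}x_0^n=q^{2n}x_0^nx_{-1}+(1-q^{2n})x_0^{n-1}.
\]
Since $q^{-n^2/2}(1-q^{2n})=\kappa\,[n]\,q^{-(n-1)^2/2}$, we obtain
\begin{align*}
\Theta\,(K^{-1}\otimes x_1)-(K^{-1}\otimes x_1)\,\Theta&=\Theta\,(\kappa FK^{-1}\otimes1),\\
(K\otimes x_{-1})\,\Theta-\Theta\,(K\otimes x_{-1})&=(\kappa KF\otimes1)\,\Theta.
\end{align*}
These are the assertions for $x_0$ and for $x_{-2}$.

(c) \emph{All other generators.} Now $x$ and $y=T_ix$ lie both in levels $\ge1$ or both in levels $\le-2$. So $\varrho(y)=(S_i\otimes T_i)\varrho(x)=K_{\pm\wt y}\otimes y$, with the sign $+$ in the first case. The element $x$ $q$-commutes with $x_{i,-1}$. Applying $T_i$ gives $x_{i,0}\,y=q^{\mp(\alpha_i,\wt y)}y\,x_{i,0}$. Hence $K_{\pm\wt y}\otimes y$ commutes with $F_i\otimes x_{i,0}$, and so with $\Theta_i$.
\end{proof}

\subsection{The bimodules $B_V$}

Let $B_V=V\otimes_RA$, graded by total weight. We write $vx$ for $v\otimes x$. The algebra $A_\F$ acts on $B_V\otimes\F$ on the right by multiplication and on the left through $\varrho$. Define bijections of $B_V$ by
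\[
\Phi_i(v\otimes x)=\Theta_i(S_iv\otimes T_ix),\qquad \Phi=\Phi_{i_1}\cdots\Phi_{i_l}\circ(\sigma\otimes\sigma).
\]
Proposition \ref{prop:inter} says that $\Phi_i(xby)=T_i(x)\Phi_i(b)T_i(y)$. Hence $\Phi(xby)=\tau(x)\Phi(b)\tau(y)$, and $\Phi$ acts on weights by $w$. By construction $\Phi(v)=\cL\,(v\otimes1)$ for an invertible element $\cL\in\End V\otimes A_0$, and
\begin{equation}\label{eq:L}
\cL\equiv\exp(\xi_1\otimes P_1)\cdots\exp(\xi_l\otimes P_l)\,\dot w\pmod h,
\end{equation}
where $\xi_k\in\g$ is a nonzero root vector of weight $-\beta_k$.

\begin{lemma}\label{lem:B}
\begin{enumerate}
\item $B_V$ is an $A$-bimodule, and $xb\equiv bx\pmod h$ for $x\in A$ and $b\in B_V$.
\item $B_V\otimes_AB_{V'}=B_{V\otimes V'}$, and under this identification $\Phi\otimes\Phi=\Phi$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The elements $x\in A$ with $xb-bx\in hB_V$ for all $b\in B_V$ form a subalgebra. It contains all $x_{i,p}$ and is stable under all $T_i^{\pm1}$, so it contains all $P_k$.

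(2) The identification is the coassociativity of $\varrho$. The equality $\Phi_i\otimes\Phi_i=\Phi_i$ amounts to
\[
(1\otimes\Delta)(\Theta_i)\,(1\otimes\Theta_i)=(\Delta\otimes1)(\Theta_i)\,(\Theta_i\otimes1).
\]
This follows by computing $S_i$ on a triple tensor product in two ways from \eqref{eq:Theta}.
\end{proof}

\subsection{Localization}

Since $\cL$ is invertible, $\Phi^{n+1}(V)A_n=\Phi^n(V)A_n$. So for an interval $J=[r,s)$, where $r=-\infty$ and $s=\infty$ are allowed, the subspace
\[
B_{V,J}=\Phi^n(V)\,A_J\qquad(n\in\Z,\ r\le n\le s)
\]
does not depend on $n$. We often write $B_J$.

\begin{lemma}\label{lem:loc}
\begin{enumerate}
\item $B_J$ is an $A_J$-bimodule, and $B_{V,J}\otimes B_{V',J}$ maps into $B_{V\otimes V',J}$.
\item For integers $r<n<s$, multiplication gives isomorphisms
\[
B_{[n,s)}\otimes_RA_{[r,n)}\cong B_{[r,s)}\cong A_{[n,s)}\otimes_RB_{[r,n)}.
\]
\item If $y\in A_{\ge n+m}$ and $b\in B_{<n}$, then $yb=q^{(\wt y,\wt b)}by$. If $y\in A_{<n}$ and $b\in B_{\ge n+m}$, then $yb=q^{-(\wt y,\wt b)}by$.
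\item If $b\in B_{V,\ge m}$ and $b'\in B_{V',<0}$, then $c(b\otimes b')=q^{(\wt b,\wt b')}\,b'\otimes b$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $y\in A_{\ge0}$ (upper sign) or $y\in A_{<0}$ (lower sign), the definition of $\varrho$ gives
\begin{equation}\label{eq:tri}
yv=q^{\pm(\wt y,\wt v)}vy+\sum v''y''.
\end{equation}
Here the $y''$ lie in the same half of $A$ as $y$, and the $v''$ have higher, respectively lower, weight than $v$.

(1) By \eqref{eq:tri} the first claim holds for $B_{\ge0}$ and $B_{<0}$. Powers of $\Phi$ give it for all half lines, and $B_{[r,s)}=B_{\ge r}\cap B_{<s}$. The second claim then follows from Lemma \ref{lem:B}(2).

(2) For the first isomorphism use the right basis $\Phi^s(V)$. For the second we may assume $r=0$. By (1) and \eqref{eq:tri}, the map $A_{[0,s)}\otimes V\to B_{[0,s)}$ is triangular, hence bijective, for every $s$. The claim follows.

(3) Using $\Phi$, reduce the two statements to $n=0$ and to $n=-m$. Then $\varrho(y)=K_{\pm\wt y}\otimes y$, and we apply \eqref{eq:boson}.

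(4) Let $v'\in V'$ be a highest weight vector. Then $xv'=q^{(\wt x,\wt v')}v'x$ for $x\in A_{\ge0}$. Since $b\in VA_{\ge0}$, the formula for $b'=v'$ follows from \eqref{eq:c}. The map $c$ is a bimodule map, so by (3) the formula holds for $b'=yv'y'$ with $y,y'\in A_{<0}$. These elements span $B_{V',<0}$ over $\F$, because $f_iv$ is a $q$-commutator of $x_{i,-1}$ and $v$.
\end{proof}

\section{The algebra $\Ht$ and its $K$-matrix}\label{sec:cocenter}

We now pass to twisted cocenters, define their product, and prove Theorem \ref{B}.

\subsection{Twisted cocenters}

For a nonempty interval $J=[r,s)$ put
\[
M_{V,J}=B_{V,J}\big/\operatorname{span}\{by-\tau(y)b\mid b\in B_{V,J},\ y\in A_{[r,s-1)}\}.
\]
Let $M_V=M_{V,\Z}$, with projection $\pi:B_V\to M_V$. Thus
\begin{equation}\label{eq:trace}
\pi(by)=\pi(\tau(y)b).
\end{equation}
For the trivial module $V=R$ we obtain $M_R=\Ht$.

\begin{lemma}\label{lem:window}
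The map $M_{V,J}\to M_V$ is bijective for every nonempty interval $J$. In particular, $\pi$ restricts to an isomorphism $B_{V,[n,n+1)}\cong M_V$ for each $n$.
\end{lemma}

\begin{proof}
By passing to direct limits, it suffices to show that $M_{V,J}\to M_{V,J'}$ is bijective when $J=[r,s)$ is finite and $J'$ has one more element.

Let $J'=[r-1,s)$. By Lemma \ref{lem:loc}(2) we can define $\rho:B_{J'}\to B_J$ by
\[
\rho(bx)=\tau(x)b\qquad(b\in B_J,\ x\in A_{r-1}).
\]
It is the identity on $B_J$, and it does not change classes in $M_{V,J'}$. It remains to show that it sends relations to relations. Let $y\in A_{[r-1,s-1)}$, and write $xy=\sum y'x'$ with $y'\in A_{[r,s-1)}$ and $x'\in A_{r-1}$. Then
\[
\rho(bxy)=\sum\tau(x')b\,y',\qquad
\rho(\tau(y)bx)=\tau(xy)b=\sum\tau(y')\,\tau(x')b.
\]
The difference is a sum of relations for $J$.

For $J'=[r,s+1)$ use $\rho(xb)=b\,\tau^{-1}(x)$, where $x\in A_s$. Given $y\in A_J$, write $\tau(y)x=\sum x'\tau(y')$ with $x'\in A_s$ and $y'\in A_{[r,s-1)}$. Then $\rho(xby)=\sum b\,\tau^{-1}(x')y'$ and $\rho(\tau(y)xb)=\sum\tau(y')b\,\tau^{-1}(x')$, and we conclude as before.
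\end{proof}

\subsection{The product}

Since $w-1$ is invertible, we may define a rational bilinear form on weights by $\langle\mu,\nu\rangle=((w-1)^{-1}\mu,\nu)$. It is $w$-invariant, and
\begin{equation}\label{eq:form}
\langle w\mu,\nu\rangle=\langle\mu,\nu\rangle+(\mu,\nu),\qquad
\langle\mu,w\nu\rangle=\langle\mu,\nu\rangle-(\mu,w\nu).
\end{equation}

\begin{proposition}\label{prop:product}
There are unique bilinear maps $*:M_V\times M_{V'}\to M_{V\otimes V'}$ such that
\begin{equation}\label{eq:star}
\pi(b)*\pi(b')=q^{\langle\wt b,\wt b'\rangle}\,\pi(b\otimes b')
\end{equation}
whenever $b\in B_{V,\ge n}$, $b'\in B_{V',<n'}$ and $n\ge n'+m$. They are natural in $V$ and $V'$ and associative, with unit $\pi(1)$. For arbitrary $b,b'$ we have
\begin{equation}\label{eq:modh}
\pi(b)*\pi(b')\equiv\pi(b\otimes b')\pmod h.
\end{equation}
\end{proposition}

\begin{proof}
Fix $n$ and $n'$. For $y\in A_{\ge n}$ and $y'\in A_{<n'-1}$, Lemma \ref{lem:loc}(3) and \eqref{eq:trace} give
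\begin{align}
\pi(by\otimes b')&=q^{(\wt y,\wt b')}\,\pi(\tau(y)b\otimes b'),\notag\\
\pi(b\otimes b'y')&=q^{-(\wt b,\,w\wt y')}\,\pi(b\otimes\tau(y')b').\label{eq:second}
\end{align}
By \eqref{eq:form}, the right side of \eqref{eq:star} therefore descends to $M_{V,\ge n}\times M_{V',<n'}$. This is $M_V\times M_{V'}$ by Lemma \ref{lem:window}. Increasing $n$ or decreasing $n'$ does not change the resulting map, so it is independent of both.

For associativity, choose three representatives in three intervals that are far apart and use Lemma \ref{lem:loc}(1). Naturality and the unit are clear. Modulo $h$, Lemma \ref{lem:B}(1) shows that the two displayed identities hold without any condition on supports. This gives \eqref{eq:modh}.
\end{proof}

In particular $\Ht$ is an $R$-algebra, and each $M_V$ is an $\Ht$-bimodule. Put $p_k=\pi(P_k)$ for $1\le k\le l$. We omit $*$ in products inside $\Ht$.

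\begin{theorem}\label{thm:PBW}
The algebra $\Ht$ is a noetherian domain, and the monomials $p_1^{a_1}\cdots p_l^{a_l}$ form an $R$-basis of it. Moreover $\Ht/h\Ht=\C[p_1,\dots,p_l]$.
\end{theorem}

\begin{proof}
Filter $A$ by the number of generators $x_{i,p}$, and let $\mathcal F^n$ be the image of this filtration under $\tau^n$. It depends only on $n$ modulo $m$. The ordered monomials form a basis adapted to every $\mathcal F^n$, since $\bT_{nl}^{-1}$ sends them to the ordered monomials of a shifted word. Define
\[
A^{\le d}=\sum_{d_1+\dots+d_m=d}\ \bigcap_{n=1}^m\mathcal F^n_{\le d_n}.
\]
This is a $\tau$-stable algebra filtration. The degree of an ordered monomial is the sum of its $m$ degrees. For $n<n'$, a monomial in $A_n$ and a monomial in $A_{n'}$ $q$-commute up to terms of lower degree. Indeed, by \eqref{eq:boson} their $q$-commutator has lower degree in $\mathcal F^{n'}$.

Filter $\Ht$ by the subspaces $\pi(A^{\le d})$. The maps $\rho$ in Lemma \ref{lem:window} do not raise degrees, so $\pi:A_0\to\Ht$ is an isomorphism of filtered modules. Let $x,y\in A_0$ be monomials. By \eqref{eq:trace} we have $\pi(\tau^{n+1}(x)y)=\pi(y\tau^n(x))$. For $n\ge1$ this is a power of $q$ times $\pi(\tau^n(x)y)$, up to lower terms. Descending from large $n$ to $n=0$, we obtain
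\[
\pi(x)*\pi(y)=q^{\chi(\wt x,\wt y)}\pi(yx)+\text{lower terms},
\]
for a bilinear form $\chi$. So $\operatorname{gr}\Ht$ is a twist of $(\operatorname{gr}A_0)^{\rm op}$ by a bicharacter. By Lemma \ref{lem:PBW} it is an iterated Ore extension of $R$ in the symbols of the $p_k$. This proves the first assertion, and the second follows from \eqref{eq:modh}.
\end{proof}

\subsection{The monoidal functor}

\begin{theorem}\label{thm:monoidal}
The map $V\otimes_RM_{V'}\to M_{V\otimes V'}$, $v\otimes\xi\mapsto\pi(v)*\xi$, is bijective. Consequently $M_V\cong V\otimes_R\Ht$ as a right module, and $*$ induces isomorphisms $M_V\otimes_{\Ht}M_{V'}\cong M_{V\otimes V'}$ which make $V\mapsto M_V$ a monoidal functor.
\end{theorem}

\begin{proof}
Let $v$ have weight $\lambda$, and let $M^{<\lambda}\subset M_{V\otimes V'}$ be the image of $\sum_{\mu<\lambda}V_\mu\otimes B_{V',<0}$. By \eqref{eq:tri}, identity \eqref{eq:second} holds modulo $M^{<\lambda}$ for $b=v$, $b'\in B_{V',<0}$ and $y'\in A_{<-1}$. Hence the class of $q^{\langle\lambda,\wt b'\rangle}\pi(v\otimes b')$ modulo $M^{<\lambda}$ defines a linear map on $M_{V',<0}=M_{V'}$. Evaluating this map on representatives in $B_{V',<-m}$, we find
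\[
q^{\langle\lambda,\wt b'\rangle}\pi(v\otimes b')\equiv\pi(v)*\pi(b')\pmod{M^{<\lambda}}\qquad\text{for all }b'\in B_{V',<0}.
\]
By induction on $\lambda$, it follows that $M^{<\lambda}$ is already the image of $\sum_{\mu<\lambda}V_\mu\otimes B_{V',[-1,0)}$. Now Lemma \ref{lem:window} identifies both $V\otimes M_{V'}$ and $M_{V\otimes V'}$ with $V\otimes B_{V',[-1,0)}$. Our map becomes triangular, with powers of $q$ on the diagonal, so it is bijective. The consequences follow from the case $V'=R$ and from associativity.
\end{proof}

The left action on $M_V=V\otimes\Ht$ is an algebra homomorphism
\[
\delta_V:\Ht\longrightarrow\End V\otimes\Ht.
\]
For a left module $X$, it describes the action on $V\triangleright X:=M_V\otimes_{\Ht}X=V\otimes_RX$. The inverse of the product $*$ is an isomorphism $(V\otimes V')\triangleright X\to V\triangleright(V'\triangleright X)$. It is given by an element $\Psi_{V,V'}\in\End(V\otimes V')\otimes\Ht$, and $\Psi\equiv1\pmod h$ by \eqref{eq:modh}.

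\subsection{The universal $K$-matrix}

The bijection $\Phi$ preserves the relations \eqref{eq:trace}. So it induces an automorphism of $M_V$, natural in $V$:
\[
\cK_V(\pi(b))=\pi(\Phi(b)).
\]

\begin{theorem}\label{thm:K}
Each $\cK_V$ is a bimodule automorphism. On $M_V\otimes_{\Ht}M_{V'}=M_{V\otimes V'}$ we have
\begin{align}
\cK_{V\otimes V'}&=\cK_V\otimes\cK_{V'},\label{eq:K1}\\
\cK_V\otimes1&=c_{V',V}\,(1\otimes\cK_V)\,c_{V,V'}.\label{eq:K2}
\end{align}
\end{theorem}

\begin{proof}
The map $\Phi$ translates supports by $1$ and preserves $\langle\ ,\ \rangle$. So Lemma \ref{lem:B}(2) gives $\cK(\xi*\xi')=\cK(\xi)*\cK(\xi')$. Also $\cK_R=1$, by \eqref{eq:trace} with $b=1$. This proves the first assertion and \eqref{eq:K1}.

For $b\in B_V$ and $b'\in B_{V'}$ put $\mathsf r(\pi(b'\otimes b))=\pi(\Phi(b)\otimes b')$. This is a well defined map $M_{V'\otimes V}\to M_{V\otimes V'}$, because
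\[
\pi(\Phi(b)\otimes b'y)=\pi(\Phi(yb)\otimes b'),\qquad \Phi(by)\otimes b'=\Phi(b)\otimes\tau(y)b'.
\]
Let $\mu=\wt b$ and $\nu=\wt b'$. First take $b$ supported far above $0$ and $b'$ far below $0$. Lemma \ref{lem:loc}(4) and \eqref{eq:form} give
\[
\mathsf r\,c\big(\pi(b)*\pi(b')\big)=q^{\langle\mu,\nu\rangle+(\mu,\nu)}\pi(\Phi(b)\otimes b')=\cK_V(\pi(b))*\pi(b').
\]
Next take $b'$ far above $0$ and $b$ far below $0$. In the same way,
\[
c\big(\pi(b')*\cK_V(\pi(b))\big)=q^{\langle\nu,w\mu\rangle+(\nu,w\mu)}\pi(\Phi(b)\otimes b')=\mathsf r\big(\pi(b')*\pi(b)\big).
\]
So $\mathsf r\,c_{V,V'}=\cK_V\otimes1$ and $\mathsf r=c_{V',V}(1\otimes\cK_V)$. Together these give \eqref{eq:K2}.
\end{proof}

We also write $\cK_V$ for its matrix in $\End V\otimes\Ht$. By \eqref{eq:L} and \eqref{eq:modh},
\begin{equation}\label{eq:Kcl}
\cK_V\equiv\exp(\xi_1\otimes p_1)\cdots\exp(\xi_l\otimes p_l)\,\dot w\pmod h.
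\end{equation}

\begin{example}\label{ex:split}
Let $m=2$. Then $w=-1$, $\tau=\Sigma$ and $\langle\mu,\nu\rangle=-\frac12(\mu,\nu)$. Let $\bar x_i=\pi(x_{i,0})$, let $v\in V$, and put $s=(\alpha_i,\wt v)$. Moving $x_{i,2}$ down to level $-3$ by \eqref{eq:trace} and Lemma \ref{lem:coaction}, we find
\[
\bar x_i*\pi(v)=q^{-s}\,\pi(v)*\bar x_i-q^{-s/2}\pi(e_iv)-q^{-3s/2}\pi(f_iv).
\]
Put $\mathsf B_i=\kappa_i^{-1}q_i^{5/2}\bar x_i$, and rescale each weight space $V_\lambda$ by $q^{(\lambda,\lambda)/4}$. The formula becomes
\[
\delta_V(\mathsf B_i)=K_i^{-1}\otimes\mathsf B_i+(F_i-q_i^2E_iK_i^{-1})\otimes1.
\]
Up to the order of the tensor factors, this is the coaction on the split $\imath$quantum group $\U^\imath$ generated by the elements $F_i-q_i^2E_iK_i^{-1}$.

It follows that $\Ht\otimes\F\cong\U^\imath$. Indeed, take the algebra generated by the $F_i$, $E_iK_i^{-1}$ and $K_i^{-1}$, and divide it by the $K_i^{-1}$. The formula maps $\Ht\otimes\F$ and $\U^\imath$ onto the same subalgebra of this quotient. Both are filtered by the number of generators, and both have the Hilbert series of $\U^-$; see the proof of Theorem \ref{thm:PBW} and \cite{Let99}. Comparing leading terms in the $F_i$ shows that both maps are injective.
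\end{example}

\section{The classical limit and braid symmetries}\label{sec:limit}

In this section the maps $\delta_V$ and $\cK_V$ are used to identify the limit $q\to1$ with $U(\fk)$. We then construct the braid group action.

\subsection{First order commutators}

Let $\fn\subset A$ be the ideal generated by $h$ and all $P_k$, so that $A/\fn=\C$. It is also generated by $h$ and all homogeneous elements of nonzero weight. Hence it is stable under $\Br$ and $\sigma$. Let $\fm\subset\Ht$ be the ideal generated by $h,p_1,\dots,p_l$. By \eqref{eq:modh} we have $\pi(\fn)=\fm$.

\begin{lemma}\label{lem:first}
\begin{enumerate}
\item $[p_k,p_j]\in h\fm$ for all $k,j$.
\item There are linearly independent $\iota_1,\dots,\iota_l\in\g$ such that, for all $V$,
\[
\delta_V(p_k)\equiv1\otimes p_k+h\,\iota_k\otimes1\pmod{\End V\otimes h\fm}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For $b\in B_V$, \eqref{eq:trace} gives $\pi(\tau^{n+1}(P_k)b)-\pi(\tau^n(P_k)b)=-\pi([\tau^nP_k,b])$. For $n\gg0$ the element $\pi(\tau^n(P_k)b)$ is a power of $q$ times $p_k*\pi(b)$. For $n\ll0$ it is a power of $q$ times $\pi(b)*p_k$. Both products lie in $M_V\fm$. Summing over a large range of $n$, we get
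\begin{equation}\label{eq:tele}
p_k*\pi(b)-\pi(b)*p_k\equiv-\sum_n\pi([\tau^nP_k,b])\pmod{hM_V\fm}.
\end{equation}

(1) Take $b=P_j$. For $x\in A$ let $\omega(x)\in\C$ be the class of $h^{-1}[x,P_j]$ modulo $\fn$. This function vanishes on $R+hA+\fn^2$. By Lemma \ref{lem:PBW} we have $\omega(P_s)=0$ unless $s=j\pm N$; for $|s-j|<N$ this is because $\beta_s+\beta_j\neq0$. Also $\omega(P_{j+N})=-\omega(P_{j-N})$. Hence $\sum_n\omega(\Sigma^{2n}x)=0$ for every $x$. Since $\tau^m=\Sigma^2$, we get $\sum_n\omega(\tau^nP_k)=0$, and (1) follows from \eqref{eq:tele}.

(2) Take $b\in V$. Let $\varepsilon(x)\in\End(V/hV)$ be the class of $h^{-1}(\varrho(x)-1\otimes x)$ modulo $\fn$. Again $\varepsilon$ vanishes on $R+hA+\fn^2$, and it preserves weights. We have $\varepsilon(P_s)=0$ unless $P_s$ has level $0$ or $-1$. In these two levels, $\varepsilon(P_s)$ is obtained by substituting $e_i$ or $f_i$ for the generators in $h^{-1}P_s$ and setting $q=1$. So it is a nonzero root vector of weight $\beta_s$, independent of $V$.

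Therefore $\iota_k=-\sum_n\varepsilon(\tau^nP_k)$ lies in $\bigoplus_n\g_{w^n\beta_k}$, and its component of weight $\beta_k$ is $-\varepsilon(P_k)\ne0$. The $\iota_k$ are linearly independent by Lemma \ref{lem:word}, and the congruence is \eqref{eq:tele}.
\end{proof}

\subsection{The algebra $\Ut$}

\begin{definition}
Let $\Ut=\sum_{n\ge0}h^{-n}\fm^n\subset\Ht\otimes\F$. It is the $R$-algebra generated by the elements $y_k=h^{-1}p_k$.
\end{definition}

By Lemma \ref{lem:first}(2), $\delta_V$ maps $\Ut$ into $\End V\otimes\Ut$. So the triple $(\delta,\Psi,\cK)$ makes $\Ut$-modules into a braided module category as well.

\begin{theorem}\label{thm:limit}
The monomials $y_1^{a_1}\cdots y_l^{a_l}$ form an $R$-basis of $\Ut$, and $l=\dim\fk$. The $h$-adic completion $\widehat{\Ut}$ is isomorphic to $U(\fk)[[h]]$, in such a way that modulo $h$
\[
\delta_V(x)\equiv x\otimes1+1\otimes x\quad(x\in\fk),\qquad\Psi\equiv1,\qquad\cK_V\equiv\dot w\otimes1.
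\]
\end{theorem}

\begin{proof}
\emph{Step 1: the basis.} By Lemma \ref{lem:first}(1), reordering a product of at least $n$ of the $p_k$ changes it by an element of $h\fm^{n-1}$. By induction, $\fm^n$ is spanned by the elements $h^ap_1^{a_1}\cdots p_l^{a_l}$ with $a+\sum a_k\ge n$. With Theorem \ref{thm:PBW}, this gives the basis.

We have $[y_k,y_j]\in h^{-1}\fm$. So $1,y_1,\dots,y_l$ span a Lie subalgebra $\tilde\fl$ of $\Ut/h\Ut$. Put $\fl=\tilde\fl/\C$.

\emph{Step 2: $\fl\cong\fk$.} Since $\fm\subset h\Ut$, Lemma \ref{lem:first}(2) and \eqref{eq:Kcl} give
\[
\delta_V(y_k)\equiv\iota_k\otimes1+1\otimes y_k,\qquad\cK_V\equiv\dot w\otimes1\pmod{\End V\otimes h\Ut}.
\]
As $\delta_V$ is multiplicative, $\iota:y_k\mapsto\iota_k$ is an injective Lie algebra map $\fl\to\g$. As $\cK_V$ commutes with $\delta_V(y_k)$, its image lies in $\fk$. On the other hand, $\theta$ fixes no nonzero vector of $\ft$ and has $l$ orbits on the root spaces, so $\dim\fk\le l$. Thus $\iota:\fl\cong\fk$.

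\emph{Step 3: central elements.} Let $\fz$ be the center of the reductive Lie algebra $\fk$. For $V\in\cC$, compose the bimodule maps
\[
\Ht\longrightarrow M_{V\otimes V^*}\xrightarrow{\ \cK_V\otimes1\ }M_{V\otimes V^*}\longrightarrow\Ht,
\]
where the outer maps come from the coevaluation and the pivotal evaluation in $\cC$. The composite is multiplication by a central element $C_V$. Modulo $h$, it is the trace of \eqref{eq:Kcl}. Put $\varphi_V(x)=\tr_V(x\dot w)$ for $x\in\g$. Then $z_V=h^{-1}(C_V-\tr_V\dot w)$ is a central element of $\Ut$. Its class modulo $h$ lies in $\tilde\fl$ and has image $\sum_k\varphi_V(\xi_k)y_k$ in $\fl$.

We claim that these images span the center of $\fl$. The functionals $\varphi_V$ are $\theta$-invariant, and the $\xi_k$ form a basis of $\g/(1-\theta)\g$. So it suffices to show that the $\varphi_V$ span a space of dimension at least $\dim\fz$.

The characters of $\widetilde G$ span the $G$-invariant regular functions on $G\sigma$, and the $\varphi_V$ are their differentials at $\dot w$. The $G$-conjugacy class of the semisimple element $\dot w$ is closed. Its centralizer in $G$ has Lie algebra $\fk$ and is connected, since $G$ is simply connected \cite{St68}. Let $\mathcal I$ be the ideal of this class. By complete reducibility, $\mathcal I^G$ surjects onto $(\mathcal I/\mathcal I^2)^G\cong(\fk^*)^{\fk}\cong\fz^*$. This proves the claim.

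\emph{Step 4: the isomorphism.} By Step 3, the preimage of $\fz$ in $\tilde\fl$ is central. So $\tilde\fl\cong\C\oplus\fz\oplus[\fk,\fk]$, where a basis of $\fz$ is given by the classes of some of the $z_V$. By Step 1, $\Ut/h\Ut\cong U(\fk)$. Whitehead's lemma gives $H^2([\fk,\fk],U(\fk))=0$, so the inclusion of $[\fk,\fk]$ lifts to a Lie algebra map into $\widehat{\Ut}$. Together with the chosen central elements $z_V$, it defines a homomorphism $U(\fk)[[h]]\to\widehat{\Ut}$. This is bijective modulo $h$, and hence bijective.
\end{proof}

\subsection{The complex braid group}

Let $\fc\subset\ft$ be the $\zeta$-eigenspace of $w$. The little Weyl group $W_\theta$ is the centralizer of $w$ in $W$, and it acts on $\fc$ as a complex reflection group \cite{Sp74,RLYG12}. Its braid group is $\Br_\theta=\pi_1(\fc^{\rm reg}/W_\theta,z)$. The inclusion $\fc^{\rm reg}\subset\ft^{\rm reg}$ induces a homomorphism $\Br_\theta\to\Br$.

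As observed in \cite{BM97}, its image commutes with $\tau$. Indeed, in $\Br\rtimes\langle\sigma\rangle$ the element $\tau$ is represented by the scalar rotation from $z$ to $\zeta z$ used in Lemma \ref{lem:word}. This rotation can be applied to a whole path in $\fc^{\rm reg}$.

\begin{proposition}\label{prop:braid}
The formula $\gamma\cdot\pi(x)=\pi(T_\gamma x)$ defines an action of $\Br_\theta$ on $\Ht$ and on $\Ut$ by algebra automorphisms. The induced action on $\fl\cong\fk$ is $\Ad\dot\gamma$, where $\dot\gamma\in G$ is the reduction of $S_\gamma$ modulo $h$.
\end{proposition}

\begin{proof}
Since $T_\gamma$ commutes with $\tau$, it preserves the relations \eqref{eq:trace}. It changes levels by a bounded amount, and its action on weights preserves $\langle\ ,\ \rangle$. So it respects \eqref{eq:star} for representatives that are sufficiently far apart. It preserves $\fn$, hence also $\fm$ and $\Ut$.

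Let $\Phi_\gamma$ be the product of the $\Phi_i^{\pm1}$ along a word for $\gamma$. For the same reasons, it induces a bijection of $M_V$ which is $\gamma$-semilinear on both sides. Its matrix $Q$ satisfies $Q\equiv\dot\gamma$ modulo $\fm$, and $\delta_V(\gamma\cdot y)\,Q=Q\,(1\otimes\gamma)\delta_V(y)$. Taking $y=y_k$ and reducing modulo $h$ gives $\iota(\gamma\cdot y_k)=\Ad\dot\gamma\,(\iota_k)$.
\end{proof}

\section{A Kohno--Drinfeld theorem}\label{sec:KZ}

Finally we show that a braided module category with the classical limit found in Theorem \ref{thm:limit} is unique. The $K$-matrix is what makes it rigid.

\subsection{The cyclotomic KZ equations}

Let $\Omega\in\g\otimes\g$ and $\Omega^\fk\in\fk\otimes\fk$ be the Casimir tensors of $(\ ,\ )$, and let $C^\fk\in U(\fk)$ be the Casimir element. Let $\mathcal D$ be Drinfeld's category of $\widetilde G$-modules over $\C[[h]]$, with the KZ associator and the braiding $\mathrm{flip}\circ q^\Omega$. By \cite{Dr90}, the completion of $\cC$ is braided equivalent to $\mathcal D$, by an equivalence which is the identity modulo $h$. (Drinfeld's inductive construction is made $\sigma$-equivariant by averaging at each step.)

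Let $V$ be a $\widetilde G$-module and $X$ a finite dimensional $\fk$-module, labelled by $0$. The cyclotomic KZ equations on $V^{\otimes n}\otimes X$ are
\begin{equation}\label{eq:KZ}
\frac{\partial f}{\partial z_i}=\frac{\log q}{\pi\sqrt{-1}}
\Bigg(\frac{m\,(\Omega^\fk_{i0}+\frac12C^\fk_i)}{z_i}
+\sum_{j\ne i}\sum_{a\in\Z/m}\frac{\big((\theta^a\otimes1)\Omega\big)_{ij}}{z_i-\zeta^{-a}z_j}\Bigg)f.
\end{equation}
They are invariant under permutations and under $f\mapsto\dot w_if(\dots,\zeta z_i,\dots)$. So their monodromy is a representation of the braid group of type $B_n$.

Let $\mathsf C^n=\Hom(\C[\widetilde G]^{\otimes n},U(\fk))$. This is the algebra of natural families of elements of $\End(V_1\otimes\dots\otimes V_n)\otimes U(\fk)$. Let $\Delta_0:U(\fk)\to\mathsf C^1$ be the usual coproduct.

\begin{definition}
A \emph{$\theta$-structure} consists of an algebra map $\delta:U(\fk)[[h]]\to\mathsf C^1[[h]]$ and elements $\Psi\in\mathsf C^2[[h]]$ and $\cK\in\mathsf C^1[[h]]$, subject to the following conditions.
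\begin{enumerate}
\item Modulo $h$, the triple is $(\Delta_0,1,\dot w\otimes1)$.
\item The action $V\triangleright X$ given by $\delta$, with associator $\Psi:(V\otimes V')\triangleright X\to V\triangleright(V'\triangleright X)$, makes $U(\fk)[[h]]$-modules a module category over $\mathcal D$.
\item $\cK$ commutes with the image of $\delta$ and satisfies \eqref{eq:K1} and \eqref{eq:K2}, with $\Psi$ inserted where brackets change.
\end{enumerate}
Two $\theta$-structures are \emph{equivalent} if they differ by a $\C[[h]]$-algebra automorphism of $U(\fk)[[h]]$ and a gauge transformation of $V\triangleright X$ by an element of $1+h\mathsf C^1[[h]]$.
\end{definition}

Enriquez \cite{En07} showed that the regularized holonomy $\Psi_\KZ$ of \eqref{eq:KZ} for $n=2$, together with
\[
\delta_\KZ=\Delta_0,\qquad\cK_\KZ=\dot w_1\,q^{2\Omega^\fk_{10}+C^\fk_1},
\]
forms a quasi-reflection algebra, whose braid group representations are the monodromy of \eqref{eq:KZ}; see also \cite{Bro12}. This gives all the conditions above except \eqref{eq:K1}. That identity holds too: the exponent in $\cK_\KZ$ is $\Delta_0(C^\fk)-1\otimes C^\fk$, and $\Psi_\KZ$ is invariant under $\fk$ and under $\theta\otimes\theta\otimes1$. We call this the \emph{KZ structure}.

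\subsection{Rigidity}

The spaces $\mathsf C^n$ form a complex. In leg notation, its differential in low degrees is
\begin{gather*}
du=1\otimes u-\Delta_0(u),\qquad d\eta=\eta_{2,0}-\eta_{12,0}+\eta_{1,20},\\
d\psi=\psi_{2,3,0}-\psi_{12,3,0}+\psi_{1,23,0}-\psi_{1,2,30}.
\end{gather*}
Let $\fp=(1-\theta)\g$, so that $\g=\fk\oplus\fp$. The following is known; cf.\ \cite{DNTY23}.

\begin{lemma}\label{lem:coh}
The inclusion of $\Lambda^n\fp\otimes1$ induces an isomorphism $\Lambda^n\fp\cong H^n(\mathsf C^\bullet)$.
\end{lemma}

\begin{proof}
Regard $U(\fk)$ as the $\C[\widetilde G]$-module of distributions supported at the identity on the subgroup with Lie algebra $\fk$. Then $\mathsf C^\bullet$ is the bar complex computing $\operatorname{Ext}_{\C[\widetilde G]}(\C,U(\fk))$. Compute it instead by the Koszul complex, in local coordinates adapted to the subgroup. The coordinates along the subgroup act as partial derivatives and contribute $\C$ in degree $0$. The normal coordinates act by zero and contribute $\Lambda(\g/\fk)$.
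\end{proof}

\begin{proposition}\label{prop:rigid}
Every $\theta$-structure is equivalent to the KZ structure.
\end{proposition}

\begin{proof}
Suppose that $(\delta,\Psi,\cK)$ agrees with the KZ structure modulo $h^n$, where $n\ge1$. Modulo $h^{n+1}$ write
\[
\delta(x)=\Delta_0(x)+h^na(x)\quad(x\in\fk),\qquad\Psi=\Psi_\KZ+h^n\psi,\qquad\cK=\cK_\KZ+h^n\dot w_1\eta.
\]
We shall remove $\psi$, $a$ and $\eta$ by an equivalence which is trivial modulo $h^{n-1}$. The product of these equivalences converges, and the proposition follows.

\emph{Step 1: $\psi=0$.} The pentagon axiom gives $d\psi=0$. By Lemma \ref{lem:coh}, after a gauge transformation we have $\psi\in\Lambda^2\fp$. The two braidings in \eqref{eq:K2} are conjugated by $\Psi$. They therefore differ from their KZ counterparts by the factors $1+2h^n\psi$ (on the left) and $1-2h^n\psi$ (on the right). So \eqref{eq:K2} gives
\[
\eta_{1,20}-\eta_{1,0}=2\,\big((\theta^{-1}-1)\otimes1\big)\psi.
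\]
Evaluate the first leg on any function in $\C[\widetilde G]$. The left side becomes a coboundary in $\mathsf C^1$, and the right side becomes an element of $\fp$. By Lemma \ref{lem:coh}, both vanish. As $\theta^{-1}-1$ is invertible on $\fp$, we get $\psi=0$. As $H^0(\mathsf C^\bullet)=\C$, the $U(\fk)$-leg of $\eta$ is scalar.

\emph{Step 2: $\eta\in\fk$.} Now \eqref{eq:K1} says that $\eta$ is primitive, so $\eta\in\g$. The gauge transformation $1+h^ny$ with $y\in\fp$ leaves $\psi$ equal to zero and adds $(\theta^{-1}-1)y$ to $\eta$. So we may assume $\eta\in\fk$.

\emph{Step 3: $a=0$.} Since $\Psi$ is a module map and $\psi=0$, we have $d\,a(x)=0$. By Lemma \ref{lem:coh} we can write uniquely $a(x)=a'(x)+d\,b(x)$, with $a'(x)\in\fp$ and $b(x)$ in the augmentation ideal of $U(\fk)$. The element $d\,b(x)$ commutes with $\dot w_1$. So the commutation of $\cK$ with $\delta(x)$ gives
\[
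(\theta^{-1}-1)\,a'(x)=[\eta,x].
\]
The left side lies in $\fp$ and the right side in $\fk$. Hence $a'=0$ and $\eta\in\fz$.

Since $\delta$ is multiplicative, $a$ is a Lie algebra cocycle. By uniqueness, so is $b$, which therefore extends to a derivation of $U(\fk)$. Transport along one of the automorphisms $\exp(\pm h^nb)$ removes $a$. It does not change $\Psi$ or $\cK$ modulo $h^{n+1}$.

\emph{Step 4: $\eta=0$.} Since $\eta\in\fz$, the rule $x\mapsto x+\frac12h^{n-1}(\eta,x)$ defines an automorphism $s$ of $U(\fk)[[h]]$. Transport the KZ structure along $s$. This fixes $\Delta_0$ and adds $\frac12h^{n-1}\eta_1$ to $\Omega^\fk_{10}$. So modulo $h^{n+1}$ it adds $h^n\dot w_1\eta$ to $\cK_\KZ$. It fixes $\Psi_\KZ$ modulo $h^{n+1}$, because by the regularization the leg $0$ occurs in $\Psi_\KZ$ only from order $h^2$ on. The transported KZ structure thus agrees with ours modulo $h^{n+1}$, and we apply $s^{-1}$.
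\end{proof}

\subsection{Comparison of the two categories}

\begin{theorem}\label{thm:KD}
Let $\theta$ be stable. There is an isomorphism $\widehat{\Ut}\cong U(\fk)[[h]]$ under which the braided module category of Section \ref{sec:cocenter} is equivalent to the one given by the KZ structure. In particular, for $V\in\cC$ and a finite dimensional $\fk$-module $X$, the monodromy of \eqref{eq:KZ} is equivalent to the representation of the braid group of type $B_n$ on $V\triangleright\cdots\triangleright V\triangleright X[[h]]$ generated by $c_{V,V}$ and $\cK_V$.
\end{theorem}

\begin{proof}
Transport $(\delta,\Psi,\cK)$ along Drinfeld's equivalence and the isomorphism of Theorem \ref{thm:limit}. By Theorems \ref{thm:monoidal}, \ref{thm:K} and \ref{thm:limit}, the result is a $\theta$-structure. Now apply Proposition \ref{prop:rigid}.
\end{proof}

\begin{corollary}
If $\theta$ is stable and $\fk$ is semisimple, then the monodromy of \eqref{eq:KZ} is conjugate over $\C[[h]]$ to a representation whose matrix entries are algebraic functions of $q$.
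\end{corollary}

\begin{proof}
The algebra $\Ut$ is finitely generated over $R$. By Artin approximation \cite{Ar69}, the module $X[[h]]$ is congruent modulo $h$ to a $\Ut$-module $X'$ defined over the ring of algebraic power series. Since $H^1(\fk,\End X)=0$, the completion of $X'$ is isomorphic to $X[[h]]$. As $c$, $\delta$, $\Psi$ and $\cK$ are defined over $R$, the claim follows from Theorem \ref{thm:KD}.
\end{proof}

\end{document}
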